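\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\hG}{\widehat{\Gamma}}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{\Large Logarithmic Additive Error per Vertex for Private and Efficient\\ Spectral Sparsification via Local Certificates}
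\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the release of a sparse synthetic graph under edge differential privacy. Aamand et al.\ [ICML'25] showed that all cuts of an $n$-node graph can be released in polynomial time with multiplicative error $1+\gamma$ and additive error $n^{1.25+o(1)}$. Later work lowered the additive error to $O(n\log n/(\eps\gamma))$ [Liu, Meng '26]. This is optimal as a single bound for all cuts, but it charges a cut around a few vertices as much as a bisection.

We give a polynomial time $(\eps,\delta)$-DP algorithm whose additive error on every cut $S$ is $O(|S|\log(n/\delta)/(\eps\gamma))$. More strongly, its output $H$ is a spectral sparsifier of the input $G$: it has $O(n/\gamma^2)$ edges, and $(1-\gamma)L_G-\lambda I\preceq L_H\preceq(1+\gamma)L_G+\lambda I$ for $\lambda=O(\log(n/\delta)/(\eps\gamma))$. This value of $\lambda$ matches the known lower bound up to a constant factor. As a consequence, the Laplacian of a graph of maximum degree $\Delta$ can be released with operator norm error $\tO(\sqrt{\Delta})$.

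The main new tool is a vertex-by-vertex analysis of the dual of a regularized semidefinite program.
\end{abstract}

\section{Introduction}\label{sec:intro}

The edges of a social, financial or medical network record facts about individuals, and publishing statistics of the network can expose them. Cut values are among the most useful such statistics, since they measure how strongly a group is tied to everyone else. A convenient way to publish all of them at once is to release a synthetic graph on the same vertices. The groups of interest are often far smaller than the network, so one would like the error on a group to scale with the size of that group.

We work with \emph{differential privacy} (DP), due to Dwork, McSherry, Nissim and Smith~\cite{DMNS06}. The vertex set is public, and two weighted graphs are neighbors if their weight vectors are within distance one in $\ell_1$. An $(\eps,\delta)$-DP algorithm must have nearly the same output distribution on neighbors (Definition~\ref{def:dp}). Given $G=(V,E,w)$ with non-negative weights, the task is to privately output a non-negative weighted graph $H$ whose cut values $w_H(S)$ are close to $w_G(S)$ for all $S\subseteq V$.

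Without multiplicative error, the best possible additive error is of order $n^{1.5}$~\cite{GRU12,EKKL20,LUZ24}. Aamand, Chen, Dalirrooyfard, Mitrovi\'c, Nevmyvaka, Silwal and Xu~\cite{ACD25} were the first to go below this in polynomial time by allowing a factor $1+\gamma$. Their additive error $n^{1.25+o(1)}$ was improved to $n^{13/12+o(1)}$ for unweighted graphs by Fan et al.~\cite{FLP26}, to $O(n\log^7n/(\eps\gamma))$ by Eli\'a\v{s} et al.~\cite{EKK26}, and to $O(n\log n/(\eps\gamma))$ by Liu and Meng~\cite{LM26}, who also proved a matching lower bound.

These results allow the same additive error on every cut, so they give no approximation of a cut of weight below $n$. In a graph of degree $n^{0.1}$, this includes every cut with at most $n^{0.9}$ vertices on one side. The known size-sensitive guarantee for general graphs is $\tO(|S|\sqrt n/\eps)$~\cite{AU19,UUA21}, which does not help in this example either. We show that the factor $n$ in the bound of Liu and Meng can be replaced by $|S|$ at no other cost. The guarantee also extends from cuts to all quadratic forms of the Laplacian $L_G$.

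\begin{theorem}\label{thm:main-sparse}
Let $\eps,\gamma\in(0,1]$ and $\delta,\beta\in(0,1/2)$. There is a polynomial time $(\eps,\delta)$-DP algorithm that maps any non-negative weighted $n$-node graph $G$ to a non-negative weighted graph $H$ with $O(n/\gamma^2)$ edges such that, with probability at least $1-\beta$,
\[
\forall x\in\R^V,\quad |x^\top L_Gx-x^\top L_Hx|\le\gamma\,x^\top L_Gx+O\!\left(\frac{\log(n/(\delta\beta))}{\eps\gamma}\right)\|x\|_2^2 .
\]
In particular,
\[
\forall S\subseteq V,\quad |w_G(S)-w_H(S)|\le\gamma\,w_G(S)+O\!\left(\frac{\log(n/(\delta\beta))}{\eps\gamma}\right)\min\{|S|,|V\setminus S|\}.
\]
\end{theorem}

Table~\ref{tab:comparison} compares this with earlier work. For $|S|=\sqrt n$ and constant $\eps,\gamma$, every earlier entry is at least of order $n$, whereas ours is $O(\sqrt n\log n)$. On balanced cuts we match the bound of~\cite{LM26}, which cannot be improved.

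In fact, the bound is tight at every polynomial scale of $|S|$. By~\cite[Theorem 1.2]{LM26}, if $N$ is large, $N^{-1/3}\le\gamma\le1/4$, $\delta\le\eps/N^2$ and $\beta\le1/4$, then releasing all cuts of $N$-node graphs within a factor $1\pm\gamma$ requires additive error $\Omega(N\log N/(\eps\gamma))$. Given a graph on $N\le n$ nodes, pad it with isolated nodes, run an algorithm for $n$-node graphs, and merge the new nodes of the output into node $N$. Each cut of the result is a cut of the output with fewer than $N$ nodes on one side. So the same lower bound applies to those cuts alone. It matches Theorem~\ref{thm:main-sparse} when $N=n^{\Omega(1)}$ and $\delta,\beta$ are inverse polynomial.

We prove Theorem~\ref{thm:main-sparse} in Section~\ref{sec:sparsifier}, using a certificate theorem established in Section~\ref{sec:certificates}. Section~\ref{sec:applications} gives applications to Laplacian release, sparsest cut and expander decomposition. Section~\ref{sec:conclusion} lists open problems.

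\begin{table}[t]
\centering\small
{\renewcommand{\arraystretch}{1.45}
\begin{tabular}{c|c|c|c|c}
\textbf{Reference}&\textbf{DP}&\textbf{Multiplicative Error}&\textbf{Additive Error on $S$}&\textbf{Spectral}\\\hline
\cite{GRU12}&Pure&$1$&$O(n^{1.5}/\eps)$&No\\
\cite{UUA21}&Approx&$1$&$\tO(|S|\sqrt n/\eps)$&Yes\\
\cite{ACD25}&Approx&$1+\gamma$&$n^{1.25+o(1)}/(\eps\gamma^{1/2})$&No\\
\cite{FLP26} (unweighted)&Approx&$1+\gamma$&$n^{13/12+o(1)}/(\eps\gamma^{7/6})$&No\\
\cite{EKK26}&Approx&$1+\gamma$&$O(n\log^7n/(\eps\gamma))$&No\\
\cite{LM26}&Approx&$1+\gamma$&$O(n\log n/(\eps\gamma))$&No\\
\textbf{Theorem~\ref{thm:main-sparse}}&Approx&$1+\gamma$&$O(|S|\log n/(\eps\gamma))$&Yes
\end{tabular}}
\caption{Worst-case guarantees of polynomial time private synthetic graphs, with $\eps,\gamma,\delta,\beta$ at least inverse polynomial in $n$. The last column indicates whether the listed bound comes from a guarantee for all Laplacian quadratic forms.}
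\label{tab:comparison}
\end{table}

\subsection{Related Work}
Spectral sparsifiers were introduced by Spielman and Teng~\cite{ST11}. The variant with an added multiple of the identity is known in the non-private setting as ridge sparsification~\cite{CKLV18}. Private approximation of the Laplacian was studied in~\cite{BBDS12,AU19,UUA21}, leading to operator norm error $\tO(\sqrt n/\eps)$. For maximum degree $\Delta$, Liu, Upadhyay and Zou~\cite{LUZ24} obtain $\tO(\Delta/\eps)$. For unweighted graphs, Fan et al.~\cite{FLP26} obtain $\tO((n\Delta)^{1/4}/\sqrt\eps+1/\eps)$, along with a second bound that also depends polynomially on $n$. They also show that purely additive error $\Omega(\sqrt n)$ is necessary even for constant average degree. Thus the multiplicative term in Theorem~\ref{thm:main-sparse} is needed even for sparse inputs.

\subsection{Technical Contribution}
We first recall the framework that we build on. In this overview $\eps$ and $\gamma$ are constants.

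\paragraph{The known approach: additive error $O(n\log n)$.}
Eli\'a\v{s}, Kapralov, Kulkarni and Lee~\cite{EKKL20} run private multiplicative weights~\cite{HR10,GRU12} on a public graph $h$. To find where the error $f=w-h$ is large, they solve a semidefinite relaxation of the cut problem with a regularizer $\mu\log\det X$. The optimizer $X$ is stable, so a Gaussian sample with covariance $X$ can be published and used to update $h$. Multiplicative slack was added to this program in~\cite{FLP26,EKK26}, and~\cite{EKK26} releases the heavy part of each edge separately. Liu and Meng~\cite{LM26} split the graph into degree layers. A layer of degree $k$ gets about $k$ rounds with $\mu\approx\sqrt{k\log n}$, and discounted copies of the higher layers help to absorb the error caused by the regularizer. We use all of these ideas. The resulting guarantees concern the value of the program, which is a sum over all $n$ vertices.

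\paragraph{Our approach.}
We look at the individual dual variables. If the program has constraints $X_{vv}=1$, its multipliers $s_v$ satisfy
\[
L_f\preceq\gamma L_w+\Diag(s),\qquad s_v=\mu+\sum_u(f_{uv}-\gamma w_{uv})(1-X_{uv}).
\]
This is the familiar diagonal certificate for Max-Cut~\cite{DP93}, shifted by the regularizer. The sum involves only the pairs at $v$, and it measures the progress that a multiplicative update makes on those pairs. Unnormalized multiplicative weights has a regret bound for each coordinate separately. We can therefore hope to bound the time average of $s_v$ for each $v$, which would give a spectral guarantee. There are three obstacles.

\paragraph{A missing diagonal.}
Each round treats both $f$ and $-f$, with multipliers $s^+$ and $s^-$. Regret controls only $s^++s^-$, and either term may be very negative. So we only learn that the average of the graphs $h$ approximates $L_w$ up to some diagonal matrix. However, the formula for $s_v$ lets us estimate this matrix by a linear function of $w$ with bounded public coefficients. We release the estimate with Laplace noise, and convert the corrected matrix into a graph by post-processing.

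\paragraph{Cancelling the regularizer at every vertex.}
The term $\mu$ can be polynomial in $n$, and a vertex can take part in $\log n$ layers. We need to cancel $\mu$ so precisely that the remainders are summable over the layers. To do so we prescribe $X_{vv}=1+\alpha_v$, where $\alpha_v$ is $\mu$ divided by a noisy degree. This is roughly the variance that the regularizer forces on vertex $v$ alone. With this choice the remainder in layer $j$ is $O(2^{-j/2}\log n)$ per vertex (Theorem~\ref{thm:certificate}).

\paragraph{Keeping degrees bounded.}
To control the sampling noise at each vertex, we scale down the edges of any vertex whose degree in $h$ becomes too large. This harms the regret of its neighbors. A maximum principle shows that the average rate of scaling is $O(\gamma)$ everywhere, and the harm is then bounded by $O(\gamma)L_w$ (Lemma~\ref{lem:regret}).

\section{Preliminaries}\label{sec:prelim}

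Throughout, $n=|V|\ge2$, logarithms are natural, and $(t)_+=\max\{t,0\}$. Products, powers and inequalities of vectors are taken coordinatewise. A statement containing $\pm$ is asserted for both signs. We write $A\preceq B$ if $B-A$ is positive semidefinite, and $\tO$ hides factors polylogarithmic in $n/\delta$. We fix
\[
\ell=\log\frac{20n^2}{\delta\beta},\qquad J=\lceil\log_2n\rceil\le n-1 .
\]
As in~\cite{EKK26}, running time refers to real arithmetic with exact Laplace and Gaussian sampling. Convex programs are only solved approximately; see Appendix~\ref{app:implementation}.

\begin{definition}[Edge vectors]
An edge vector $f$ assigns a real number $f_{uv}$ to every unordered pair of distinct vertices. Its degree vector $\deg(f)$ has entries $\deg_v(f)=\sum_{u\ne v}f_{uv}$. Its Laplacian $L_f$ and its degree matrix $D_f=\Diag(\deg(f))$ are the symmetric matrices with
\[
x^\top L_fx=\sum_{\{u,v\}}f_{uv}(x_u-x_v)^2,\qquad x^\top D_fx=\sum_{\{u,v\}}f_{uv}(x_u^2+x_v^2).
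\]
A graph $G$ is identified with its edge vector $w\ge0$. We write $L_G=L_w$ and $w_G(S)=\one_S^\top L_G\one_S$.
\end{definition}

Vectors and matrices defined on a subset of $V$ are extended by zero. We will use the inequality
\begin{equation}\label{eq:shift}
x_u^2+x_v^2\le3x_v^2+2(x_u-x_v)^2 .
\end{equation}

\begin{theorem}[\cite{BSS12}]\label{thm:bss}
Given a non-negative weighted graph $G$ and $\gamma\in(0,1)$, one can compute in polynomial time a non-negative weighted graph $H$ with $O(n/\gamma^2)$ edges and $\pm(L_G-L_H)\preceq\gamma L_G$.
\end{theorem}

\paragraph{Differential Privacy Tools.}
Our notion of neighbors includes the single-edge notion used in~\cite{ACD25}.

\begin{definition}[Differential privacy]\label{def:dp}
Graphs $w,w'$ are neighbors if $\|w-w'\|_1\le1$. An algorithm $\mathcal A$ is $(\eps,\delta)$-DP if $\Pr(\mathcal A(w)\in O)\le e^\eps\Pr(\mathcal A(w')\in O)+\delta$ for all neighbors and all events $O$. We write $\eps$-DP when $\delta=0$.
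\end{definition}

\begin{theorem}[\cite{DMNS06,DR14}]\label{thm:composition}
Adding independent Laplace noise $\Lap(s/\eps)$ to each coordinate of a function of $\ell_1$-sensitivity $s$ is $\eps$-DP. An adaptive composition of $(\eps_i,\delta_i)$-DP algorithms, followed by any post-processing, is $(\sum_i\eps_i,\sum_i\delta_i)$-DP.
\end{theorem}

Recall that $|\Lap(s)|>s\ell$ with probability $e^{-\ell}$. The next lemma is the private peeling procedure of~\cite{DHL25}, with doubling thresholds as in~\cite{LM26}. Appendix~\ref{app:peeling} has a proof of this version.

\begin{lemma}[Private peeling]\label{lem:peeling}
Let $k_j=2^jk_0$ with $k_0\ge60\ell/\eps$. There is a polynomial time $(\eps/5)$-DP algorithm that, given a graph $b$ with weights at most $k_0$, outputs sets $V=V_0\supseteq\dots\supseteq V_J\supseteq V_{J+1}=\emptyset$ and an ordering of $V$ in which every $V_j$ is a suffix. With probability at least $1-3n^2e^{-\ell}$:
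\begin{itemize}
\item[(i)] for $j\ge1$, every $v\in V_j$ has total weight at least $k_j$ to $V_j$;
\item[(ii)] for $j\ge0$, every $v\in V_j\setminus V_{j+1}$ has total weight at most $4k_j$ to later vertices.
\end{itemize}
\end{lemma}

\section{Private Spectral Sparsifier}\label{sec:sparsifier}

We begin with the semidefinite program and its two properties, which are proved in Section~\ref{sec:certificates}. For a vertex set $W$, a number $\mu>0$, a vector $\alpha\in(0,1/4]^W$ and an edge vector $m$ on $W$, let
\begin{equation}\label{eq:sdp}
X_{\mu,\alpha}(m)=\argmax\bigl\{\mu\log\det X-\tr(L_mX)\;:\;X\succ0,\ X_{vv}=1+\alpha_v\text{ for all }v\in W\bigr\}.
\end{equation}
To this matrix $X$ we associate three edge vectors:
\begin{equation}\label{eq:rq}
r_{uv}=\frac{X_{uu}+X_{vv}}2-X_{uv},\qquad a_{uv}=\frac{\alpha_u+\alpha_v}2,\qquad q_{uv}=r_{uv}-a_{uv}=1-X_{uv}.
\end{equation}
Note that $|X_{uv}|\le5/4$ and $0\le r\le3$. If $z\sim N(0,X)$, then $(z_u-z_v)^2/2$ is $r_{uv}$ times the square of a standard Gaussian.

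\begin{theorem}[Local certificate]\label{thm:certificate}
Let $\lambda,\mu>0$, and let $p\ge0$ and $f$ be edge vectors on $W$ with $\|p-f\|_\infty\le3\lambda$. Suppose that a positive vector $\hat d$ satisfies $\deg(p)\le\hat d\le\deg(p)+\lambda$, and that $\alpha_v=\mu/\hat d_v\le\bar\alpha\le1/4$ for all $v$. Then the vectors $r,q$ of $X_{\mu,\alpha}(p-f)$ satisfy
\begin{itemize}
\item[(a)] $L_f\preceq D_{fq}-D_{p(r-3\bar\alpha)_+}+2L_p+28\bar\alpha\lambda I$;
\item[(b)] $\deg(fq)\ge\deg(f)-2\hat d$.
\end{itemize}
\end{theorem}

\begin{lemma}[Stability]\label{lem:stability}
Let $P$ and $Q$ be the densities of $N(0,X_{\mu,\alpha}(m))$ and $N(0,X_{\mu,\alpha}(m'))$. If $\nu\ge1$ and $24\nu\|m-m'\|_1\le\mu$, then
\[
\log\E_{z\sim P}\bigl[(P(z)/Q(z))^\nu\bigr]\le144\,\nu^2\|m-m'\|_1^2/\mu^2 .
\]
\end{lemma}

\paragraph{Parameters.}
Assume $\gamma\le1/240$. For a sufficiently large absolute constant $C_0$ and $0\le j\le J$, set
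\[
\lambda=\frac{C_0\ell}{\eps\gamma},\qquad\eta=\frac{\gamma}{1000},\qquad k_j=\frac{2^j\lambda}{\gamma},\qquad\mu_j=\frac{2^{j/2}\lambda}4,\qquad T_j=2^j\left\lceil\frac{\ell}{\eta^2}\right\rceil .
\]
Let $b=\min\{w,\lambda\}$ be the capped input. Given sets $V_j$ from Lemma~\ref{lem:peeling}, let $F_j$ consist of the pairs contained in $V_j$ but not in $V_{j+1}$. Let $b^j$ be the restriction of $b$ to $F_j$, so that $b=\sum_jb^j$. The \emph{slack graph} of layer $j$ is the following graph on $V_j$, where $\one$ denotes the complete graph:
\begin{equation}\label{eq:slack}
p^0=\gamma\sum_{i\ge0}2^{-i}b^i+\frac{\lambda}{n-1}\one,\qquad p^j=\gamma\sum_{i\ge j}2^{j-i}b^i\quad(j\ge1).
\end{equation}

\begin{algorithm}[t]
\begin{algorithmic}[1]
\STATE \textbf{Input:} a graph $w$ on $V$; parameters $\eps,\delta,\beta,\gamma$.
\STATE Let $b=\min\{w,\lambda\}$, and let $\hat w_e=(w_e-b_e+\Lap(30/\eps)-\gamma\lambda)_+$ for every pair $e$.\label{ln:heavy}
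\STATE Compute $V_0,\dots,V_J$ by applying Lemma~\ref{lem:peeling} to $b$.\label{ln:peel}
\STATE Let $\hat d^j_v=\max\{2^j\lambda,\ \deg_v(p^j)+\lambda/2+\Lap(30/\eps)\}$ for all $j$ and $v\in V_j$. Let $\kappa=\hat d^0$.\label{ln:degrees}
\FOR{each $j$ with $F_j\ne\emptyset$}
\STATE Let $\alpha_v=\mu_j/\hat d^j_v$ and $K_v=2^{j+2}\kappa_v/\gamma$ for $v\in V_j$. Let $h=\lambda/n$ on $F_j$ and $h=0$ elsewhere.
\FOR{$T_j$ rounds}
\STATE Let $f=b^j-h$. Independently for both signs, draw $z^\pm\sim N(0,X_{\mu_j,\alpha}(p^j\mp f))$ on $V_j$.
\STATE Let $\hat r^\pm_{uv}=\min\{(z^\pm_u-z^\pm_v)^2/2,\ 1/(4\eta)\}$ and $g^\pm=\pm\hat r^\pm-\eta(\hat r^\pm)^2$.
\STATE Let $\tilde h=\min\{\lambda,\ h(1+\eta g^++\eta g^-)\}$.\label{ln:update}
\STATE Let $\theta_v=\log\max\{1,\deg_v(\tilde h)/K_v\}$, and set $h_{uv}\gets\tilde h_{uv}e^{-\theta_u-\theta_v}$.\label{ln:scale}
\ENDFOR
\STATE Let $\bar h^j$ be the average of the values of $h$ at the start of these rounds.
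\ENDFOR
\STATE Let $\bar h=\sum_j\bar h^j$ and $M=L_{\hat w+\bar h}+\Diag(\hG^++\xi)$, with independent $\xi_v\sim\Lap(6\bar c/\eps)$.\label{ln:diag}
\STATE \textbf{return} a graph $\tG$ with $\pm(L_{\tG}-M)\preceq80(\gamma L_{\tG}+\lambda I)$, or the empty graph if none is found.\label{ln:fit}
\end{algorithmic}
\caption{Private spectral approximation. The quantities $\hG^+$ and $\bar c$ are defined by \eqref{eq:gamma} and \eqref{eq:c}.}
\label{alg:main}
\end{algorithm}

\paragraph{The diagonal correction.}
Consider a round of layer $j$ in Algorithm~\ref{alg:main}. Let $r^\pm,q^\pm$ be the vectors \eqref{eq:rq} of its two covariance matrices. The \emph{exact} and \emph{sampled certificates} of the round are, respectively, the vertex vectors
\begin{equation}\label{eq:gamma}
\deg\bigl(\pm fq^\pm-10\eta\,b^j(r^\pm)^2\bigr)\qquad\text{and}\qquad\deg\bigl(f(g^\pm\mp a)-\eta\,b^j(g^\pm)^2\bigr).
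\end{equation}
Let $\Gamma^\pm_j$ and $\hG^\pm_j$ be their averages over the rounds of layer $j$. Put $\Gamma^\pm=\sum_j\Gamma_j^\pm$ and $\hG^\pm=\sum_j\hG_j^\pm$. For $e\in F_j$, the coefficient of $b_e$ in $\hG^+$ is
\begin{equation}\label{eq:c}
c_e=\frac1{T_j}\sum_{\text{rounds of layer }j}\bigl(g_e^+-a_e-\eta(g_e^+)^2\bigr),\qquad\text{and we set}\quad\bar c=\max\{1,\|c\|_\infty\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1]$, $\delta,\beta\in(0,1/2)$ and $\gamma\in(0,1/240]$. Algorithm~\ref{alg:main} is $(\eps,\delta/2)$-DP. With probability at least $1-\beta/2$, it outputs a non-negative weighted graph $\tG$ with
\[
\pm(L_G-L_{\tG})\preceq240(\gamma L_G+\lambda I).
\]
\end{theorem}

The next three subsections prove the theorem. The following facts hold in every round of layer $j$, for all outcomes of the noise, directly from the definitions:
\begin{gather}
0\le h\le\lambda,\qquad\deg(h)\le K,\qquad\|p^j\mp f\|_\infty\le3\lambda,\qquad\alpha\le\bar\alpha_j:=2^{-j/2}/4,\label{eq:invariants}\\
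0\le\eta g^+\le\tfrac14,\qquad-\tfrac5{16}\le\eta g^-\le0,\qquad|g^\pm|\le\tfrac54\hat r^\pm .\label{eq:g}
\end{gather}
In particular, $h$ stays positive on $F_j$.

\subsection{Privacy Guarantee}

Let $w,w'$ be neighbors. The maps $w\mapsto b$ and $w\mapsto w-b$ do not increase $\ell_1$ distances. For fixed sets $V_j$, the list of all degrees $\deg_v(p^j)$ has $\ell_1$-sensitivity at most $4\gamma\le1$. So Lines~\ref{ln:heavy}--\ref{ln:degrees} together cost $\eps/30+\eps/5+\eps/30\le\eps/3$.

Fix the output of these lines, and regard the Gaussian samples as the output of the loops. The earlier samples determine $h$. Hence, given the same earlier samples, the vectors $p^j\mp f$ for the two inputs differ in $\ell_1$ by at most
\[
\Delta_j=2\sum_{i\ge j}2^{j-i}\|b^i-(b')^i\|_1 .
\]
Here $\Delta_j\le2$ and $\sum_j\Delta_j\le4$, so $\sum_j\Delta_j^2\le8$. Let $\nu=6\ell/\eps$. For large $C_0$ we have $24\nu\Delta_j\le\mu_j$. Let $\Lambda$ be the likelihood ratio of the whole sequence of samples under $w$ and $w'$. Applying Lemma~\ref{lem:stability} conditionally to each sample gives, on input $w$,
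\[
\log\E[\Lambda^\nu]\le\sum_j2T_j\cdot\frac{144\nu^2\Delta_j^2}{\mu_j^2}=O\!\left(\frac{\nu^2T_0}{\lambda^2}\right)=O\!\left(\frac{\ell}{C_0^2}\right),
\]
which is at most $\ell$ for large $C_0$. By Markov's inequality, $\Pr(\Lambda>e^{\eps/3})\le e^{\ell-2\ell}\le\delta/2$. So the loops are $(\eps/3,\delta/2)$-DP.

Finally, fix the samples as well. Then $c$ and $\bar h$ are fixed, and $\hG^+$ equals $\deg(cb)$ plus a fixed vector. Its $\ell_1$-sensitivity is at most $2\bar c$, so Line~\ref{ln:diag} is $(\eps/3)$-DP. Line~\ref{ln:fit} is post-processing. Theorem~\ref{thm:composition} gives the privacy claim.

\subsection{Success Probability}

With probability at least $1-5n^2e^{-\ell}$, the conclusions of Lemma~\ref{lem:peeling} hold and every Laplace variable in Lines~\ref{ln:heavy} and~\ref{ln:degrees} has magnitude at most $30\ell/\eps\le\gamma\lambda$. From now on we fix such an outcome of Lines~\ref{ln:heavy}--\ref{ln:degrees}.

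\begin{lemma}\label{lem:preprocessing}
The following statements hold.
\begin{itemize}
\item[(a)] $|w-b-\hat w|\le2\gamma b$.
\item[(b)] $\deg(p^j)\le\hat d^j\le\deg(p^j)+\lambda\le2^{j+1}\kappa$ on $V_j$, for every $j$.
\item[(c)] $\lambda+\gamma\sum_j2^{-j}\deg(b^j)\le\kappa$. In particular, $\deg(b^j)\le K/4$ in layer $j$.
\item[(d)] $\Diag(\kappa)\preceq2\gamma L_b+14\lambda I$.
\end{itemize}
\end{lemma}
\begin{proof}
If $w_e\le\lambda$, then $\hat w_e=0=w_e-b_e$. Otherwise $b_e=\lambda$ and the error is at most $2\gamma\lambda$. This is (a).

We claim that $\deg_v(p^j)\ge2^j\lambda$ for $v\in V_j$. For $j=0$ this comes from the complete graph in \eqref{eq:slack}. For $j\ge1$, let $i\ge j$ be such that $v\in V_i\setminus V_{i+1}$. All pairs between $v$ and $V_i$ lie in $F_i$, so Lemma~\ref{lem:peeling}(i) gives $\deg_v(p^j)\ge\gamma2^{j-i}k_i=2^j\lambda$. Since the noise is at most $\lambda/2$, the first two inequalities of (b) follow. Their case $j=0$ gives $\deg(p^0)\le\kappa$, which is (c). The last inequality of (b) follows from $p^j\le2^jp^0$ and $\lambda\le\kappa$.

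For (d), let $b^*=\gamma\sum_j2^{-j}b^j\le\gamma b$, so that $\kappa\le\deg(b^*)+2\lambda$. The pairs between $v\in V_j\setminus V_{j+1}$ and later vertices lie in $F_j$. By Lemma~\ref{lem:peeling}(ii), their total weight in $b^*$ is at most $\gamma2^{-j}\cdot4k_j=4\lambda$. Applying \eqref{eq:shift} to each pair, with $v$ its earlier endpoint, gives $D_{b^*}\preceq12\lambda I+2L_{b^*}$.
\end{proof}

Next we compare the exact and sampled certificates. One supermartingale covers all layers at once, which avoids losing a factor $J$.

\begin{lemma}\label{lem:concentration}
With probability at least $1-3n^2e^{-\ell}$, we have $\Gamma^\pm\le\hG^\pm+\kappa$, and also $\Gamma_j^\pm\le\hG_j^\pm+\kappa$ for every $j$.
\end{lemma}
\begin{proof}
Fix a sign and a vertex $v$. Consider a round of a layer $j$ with $v\in V_j$, condition on all earlier rounds, and drop the superscript $\pm$. For a pair $e$ we have $\hat r_e=\min\{Y,1/(4\eta)\}$, where $Y\ge0$ has moments $\E Y=r_e$, $\E Y^2=3r_e^2$ and $\E Y^3=15r_e^3$. Moreover, $Y-\hat r_e\le16\eta^2Y^3$ and $Y^2-\hat r_e^2\le4\eta Y^3$. Since $r\le3$ and $\eta\le1/1000$, this and \eqref{eq:g} give
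\begin{equation}\label{eq:moments}
0\le r-\E\hat r\le\eta r^2,\qquad2r^2\le\E\hat r^2\le3r^2,\qquad\E g^2\le5r^2 .
\end{equation}
The exact certificate at $v$ minus the sampled one is $Z=\deg_v(\tau)$, where
\[
\tau=\pm f(r-\hat r)+\eta(b^j-h)\hat r^2+\eta b^jg^2-10\eta b^jr^2 .
\]
By \eqref{eq:moments},
\[
\E\tau\le\eta r^2\bigl((b^j+h)+(3b^j-2h)+5b^j-10b^j\bigr)=-\eta(b^j+h)r^2 .
\]
By \eqref{eq:g} and $\eta\hat r\le1/4$, we also have $|\tau|\le2(b^j+h)(r+\hat r)$.

Put $B=\deg_v((b^j+h)r^2)$. We know that $\deg_v(b^j+h)\le2K_v$ and $\E(r+\hat r)^2\le6r^2$. Using Cauchy--Schwarz for the second moment, we obtain
\[
\E Z\le-\eta B,\qquad\E Z^2\le48K_vB,\qquad|Z|\le2K_v/\eta .
\]
Let $t=\eta/(48K_v)$. Then $|tZ|\le1$, and so $\E e^{tZ}\le1+t\,\E Z+t^2\,\E Z^2\le1$.

Both $K_v$ and $T_j$ are proportional to $2^j$. Thus $t=t_v/T_j$, where $t_v=\eta\gamma T_0/(192\kappa_v)\ge\ell/\kappa_v$ does not depend on the layer. Multiplying over the rounds of any fixed set $\mathcal J$ of layers gives
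\[
\E\exp\Bigl(t_v\sum_{j\in\mathcal J}(\Gamma_j-\hG_j)_v\Bigr)\le1 .
\]
So the sum exceeds $\kappa_v$ with probability at most $e^{-\ell}$. Take $\mathcal J$ to be a single layer or the set of all layers. Over both signs and all vertices, this makes at most $2n(J+2)\le3n^2$ events.
\end{proof}

It remains to bound the noise $\xi$. For $e\in F_j$, the coefficient $c_e$ is at least $-1/4$ and at most the average of $\hat r_e^+$ over layer $j$. In each round, conditionally on the past, $\E\exp(\eta\hat r_e^+)\le1+2\eta r_e^+\le e^{6\eta}$. Hence this average is at most $6+\ell/(\eta T_j)\le7$, except with probability $e^{-\ell}$. So, except with probability $n^2e^{-\ell}$, we have $\bar c\le7$ and $\|\xi\|_\infty\le42\ell/\eps\le\lambda$.

The total failure probability is at most $9n^2e^{-\ell}\le\beta/2$. The rest of the analysis is deterministic and assumes that none of these failures occurs.

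\subsection{Additive Error Upper Bound}

We show that the certificates bound the error from both sides, and then that the two sampled certificates have a small sum.

\paragraph{The certificates bound the error.}
By \eqref{eq:invariants} and Lemma~\ref{lem:preprocessing}(b), Theorem~\ref{thm:certificate} applies to $p^j$ and $\pm f$ in every round of layer $j$. For $0\le r\le3$ we have
\[
r^2\le2(r-3\bar\alpha_j)_+^2+18\bar\alpha_j^2\le6(r-3\bar\alpha_j)_++18\bar\alpha_j^2 .
\]
Since $p^j\ge\gamma b^j$ and $\gamma/6\ge10\eta$, it follows that $p^j(r-3\bar\alpha_j)_+\ge10\eta b^jr^2-\gamma2^{-j}b^j$. Averaging Theorem~\ref{thm:certificate}(a) over the rounds of the layer therefore gives
\[
\pm L_{b^j-\bar h^j}\preceq\Diag(\Gamma_j^\pm)+\gamma2^{-j}D_{b^j}+2L_{p^j}+7\cdot2^{-j/2}\lambda I .
\]
By \eqref{eq:slack}, $\sum_jL_{p^j}\preceq2\gamma L_b+2\lambda I$. Also $7\sum_j2^{-j/2}\le24$. Summing over $j$ and using Lemmas~\ref{lem:preprocessing}(c) and~\ref{lem:concentration}, we get
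\begin{equation}\label{eq:two-sides}
\pm L_{b-\bar h}\preceq\Diag(\hG^\pm)+2\Diag(\kappa)+4\gamma L_b+28\lambda I .
\end{equation}

\paragraph{The sum of the certificates is small.}
This is where the update rule is used.

\begin{lemma}\label{lem:regret}
$\Diag(\hG^++\hG^-)\preceq\Diag(\kappa)+24\gamma L_b$.
\end{lemma}
\begin{proof}
Fix a layer $j$. For $e\in F_j$ and $t>0$, let $\Phi_e(t)=b_e\log(b_e/t)-b_e+t\ge0$, with $0\log0=0$. Let $\Phi_v$ be the sum of $\Phi_e(h_e)$ over the pairs $e\in F_j$ at $v$. Since $b\le\lambda$ and $h$ starts at $\lambda/n$, initially $\Phi_v\le\ell(\deg_v(b^j)+\lambda)$.

\emph{Regret at one vertex.} Let $g=g^++g^-$. By \eqref{eq:g}, $|\eta g|\le1/2$ and $g^2\le(g^+)^2+(g^-)^2$. The inequality $\log(1+t)\ge t-t^2$ for $|t|\le1/2$ gives
\[
\Phi_e(h_e)-\Phi_e\bigl(h_e(1+\eta g_e)\bigr)=b_e\log(1+\eta g_e)-\eta h_eg_e\ge\eta f_eg_e-\eta^2b_e\bigl((g_e^+)^2+(g_e^-)^2\bigr).
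\]
Capping at $\lambda$ cannot increase $\Phi_e$, because $\Phi_e$ is increasing on $[b_e,\infty)$. The terms $\mp a$ in \eqref{eq:gamma} cancel when the two signs are added. So Line~\ref{ln:update} lowers $\Phi_v$ by at least $\eta$ times the sum of the two sampled certificates at $v$.

Line~\ref{ln:scale} lowers the degree of $v$ by at least $K_v(e^{\theta_v}-1)\ge K_v\theta_v$. It therefore raises $\Phi_v$ by at most $\sum_ub^j_{uv}(\theta_u+\theta_v)-K_v\theta_v$. Let $\pi_v\ge0$ be the average of $\theta_v/\eta$ over the rounds of the layer. We sum over these rounds, divide by $\eta T_j\ge2^j\ell/\eta$, and use that the final value of $\Phi_v$ is non-negative. This gives
\begin{equation}\label{eq:local-regret}
\hG_j^++\hG_j^-\le R^j+P^j,
\end{equation}
where, for $v\in V_j$,
\[
R^j_v=\eta2^{-j}(\deg_v(b^j)+\lambda),\qquad P^j_v=\sum_ub^j_{uv}(\pi_u+\pi_v)-K_v\pi_v .
\]
Lemma~\ref{lem:preprocessing}(c) implies $\sum_jR^j\le\kappa$.

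\emph{A maximum principle.} Adding Theorem~\ref{thm:certificate}(b) for $f$ and $-f$ gives $\deg(fq^+-fq^-)\ge-4\hat d^j$ in every round. Together with $r^\pm\le3$ and Lemmas~\ref{lem:concentration} and~\ref{lem:preprocessing}, this shows that on $V_j$,
\[
\hG_j^++\hG_j^-\ge-4\hat d^j-180\eta\deg(b^j)-2\kappa\ge-11\cdot2^j\kappa .
\]
By \eqref{eq:local-regret}, $P^j_v\ge-12\cdot2^j\kappa_v=-3\gamma K_v$ for all $v\in V_j$. If $v$ maximizes $\pi_v$, then also
\[
P^j_v\le(2\deg_v(b^j)-K_v)\pi_v\le-K_v\pi_v/2 .
\]
Hence $\pi_v\le6\gamma$ at this vertex, and so at every vertex.

\emph{The cost of scaling.} For $x\in\R^V$, collect the terms containing each $\pi_v$, and use \eqref{eq:shift} and $3\deg_v(b^j)\le K_v$:
\[
\sum_vP_v^jx_v^2=\sum_v\pi_v\Bigl(\sum_ub^j_{uv}(x_u^2+x_v^2)-K_vx_v^2\Bigr)\le2\sum_v\pi_v\sum_ub^j_{uv}(x_u-x_v)^2\le24\gamma\,x^\top L_{b^j}x .
\]
Summing \eqref{eq:local-regret} over $j$ proves the lemma.
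\end{proof}

\paragraph{Combining the bounds.}
In \eqref{eq:two-sides} with the minus sign, use Lemma~\ref{lem:regret} to replace $\hG^-$ by $-\hG^+$. With Lemma~\ref{lem:preprocessing}(d), we obtain for both signs
\[
\pm\bigl(L_{b-\bar h}-\Diag(\hG^+)\bigr)\preceq3\Diag(\kappa)+28\gamma L_b+28\lambda I\preceq34\gamma L_b+70\lambda I .
\]
Lemma~\ref{lem:preprocessing}(a), $\|\xi\|_\infty\le\lambda$ and $b\le w$ now give
\begin{equation}\label{eq:M}
\pm(L_G-M)\preceq36\gamma L_G+71\lambda I .
\end{equation}
So $G$ itself is feasible in Line~\ref{ln:fit}, and any feasible $\tG$ satisfies
\[
\pm(L_G-L_{\tG})\preceq80\gamma(L_G+L_{\tG})+160\lambda I .
\]
As $80\gamma\le1/3$, this implies $L_{\tG}\preceq2L_G+240\lambda I$. Substituting back gives $\pm(L_G-L_{\tG})\preceq240(\gamma L_G+\lambda I)$, which completes the proof of Theorem~\ref{thm:main}.

\medskip
Sparsity is obtained by post-processing, as in~\cite{ACD25}.

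\begin{proof}[Proof of Theorem~\ref{thm:main-sparse}]
We first compute a private graph $\tG$ such that, with probability at least $1-\beta$,
\[
\pm(L_G-L_{\tG})\preceq\frac\gamma4L_G+\lambda'I,\qquad\lambda'=O\!\left(\frac{\ell}{\eps\gamma}\right).
\]
If $\gamma\ge1/n$, we use Theorem~\ref{thm:main} with parameter $\gamma/1000$. There are $O(n\ell/\gamma^2)$ rounds. Appendix~\ref{app:implementation} implements the algorithm in polynomial time, using the remaining halves of $\delta$ and $\beta$. If $\gamma<1/n$, we release $(w_e+\Lap(1/\eps))_+$ for every pair. With probability at least $1-\beta$ all weights are within $\ell/\eps$ of the truth, and then $\|L_G-L_{\tG}\|\le n\ell/\eps\le\ell/(\eps\gamma)$.

Let $H$ be the result of Theorem~\ref{thm:bss} on $\tG$ with parameter $\gamma/2$. Then
\[
\pm(L_G-L_H)\preceq\frac\gamma4L_G+\lambda'I+\frac\gamma2\Bigl(\frac54L_G+\lambda'I\Bigr)\preceq\gamma L_G+2\lambda'I .
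\]
For the cut bound, take $x$ to be the indicator vector of the smaller side.
\end{proof}

\section{Local Certificates}\label{sec:certificates}

We now prove the two properties of the program \eqref{eq:sdp}. Its feasible set is convex, bounded and non-empty. Its objective is strictly concave and tends to $-\infty$ as $X$ becomes singular. So there is a unique maximizer $X$, and there are Lagrange multipliers $s\in\R^W$ with
\begin{equation}\label{eq:kkt}
A:=\mu X^{-1}=L_m+\Diag(s)\succ0 .
\end{equation}
The diagonal entries of $AX=\mu I$ give one equation for each vertex:
\begin{equation}\label{eq:row}
(1+\alpha_v)A_{vv}-\sum_{u\ne v}m_{uv}X_{uv}=\mu .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:certificate}]
Let $m=p-f$ and $d=\deg(p)$. Since $A_{vv}>0$, $|X_{uv}|\le5/4$ and $\mu\le\hat d_v/4$, equation \eqref{eq:row} gives
\[
\sum_{u\ne v}f_{uv}X_{uv}\le\mu+\tfrac54d_v\le2\hat d_v .
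\]
This is (b), because $q_{uv}=1-X_{uv}$.

For (a), use $A_{vv}=s_v+\deg_v(m)$ to rewrite \eqref{eq:row} as $s_v=\mu-\alpha_vA_{vv}-\deg_v(mq)$. Let $N$ be the diagonal matrix with entries $\mu-\alpha_vA_{vv}$. Then \eqref{eq:kkt} gives $L_f\preceq L_p+D_{fq}-D_{pq}+N$. So it suffices to prove
\begin{equation}\label{eq:goal}
D_{pq}\succeq N+D_{p(r-3\bar\alpha)_+}-L_p-28\bar\alpha\lambda I .
\end{equation}

\emph{A lower bound on each $q_{uv}$.} Define
\[
t_v=A_{vv}/\hat d_v>0,\qquad\zeta_v=\min\{1/t_v,3\}-1,\qquad\omega_v=\alpha_v\zeta_v,\qquad y_v=\alpha_v+\omega_v .
\]
Then $y_v=\min\{\mu/A_{vv},3\alpha_v\}$ and $|\omega_v|\le1/2$. For any vectors $\chi,\xi$ we have $\chi^\top X\chi\ge2\chi^\top\xi-\xi^\top X^{-1}\xi$. Taking $\chi=\one_u-\one_v$ and $\xi=y_u\one_u-y_v\one_v$ gives
\[
2r_{uv}\ge2(y_u+y_v)-\frac{A_{uu}y_u^2+A_{vv}y_v^2+2m_{uv}y_uy_v}{\mu}\ge y_u+y_v-\frac{54\lambda\alpha_u\alpha_v}{\mu}.
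\]
The resulting lower bound on $r_{uv}$ is at most $3\bar\alpha$, so $r_{uv}$ exceeds it by at least $(r_{uv}-3\bar\alpha)_+$. Subtracting $a_{uv}$ yields
\begin{equation}\label{eq:q-lower}
q_{uv}\ge(r_{uv}-3\bar\alpha)_++\frac{\omega_u+\omega_v}2-\frac{27\lambda\alpha_u\alpha_v}{\mu}.
\end{equation}

\emph{Summing over pairs.} Fix $x\in\R^W$. Multiply \eqref{eq:q-lower} by $p_{uv}(x_u^2+x_v^2)$ and sum over all pairs. The left side becomes $x^\top D_{pq}x$, and the first term on the right becomes $x^\top D_{p(r-3\bar\alpha)_+}x$. The last term contributes at least $-27\bar\alpha\lambda\|x\|_2^2$, because $\sum_up_{uv}\alpha_u\alpha_v\le\bar\alpha d_v\alpha_v\le\bar\alpha\mu$.

For the middle term, observe that
\[
\frac{\omega_v}2(x_u^2+x_v^2)=\omega_vx_v^2+\omega_vx_v(x_u-x_v)+\frac{\omega_v}2(x_u-x_v)^2\ge(\omega_v-\omega_v^2)x_v^2-\frac12(x_u-x_v)^2 .
\]
Summing over ordered pairs with weights $p_{uv}$ shows that the middle term contributes at least
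\[
\sum_vd_v(\omega_v-\omega_v^2)x_v^2-x^\top L_px .
\]
We claim that $\zeta_v-\zeta_v^2/4\ge1-t_v$. If $t_v<1/3$, the left side equals $1$. Otherwise $\zeta_v-(1-t_v)=t_v\zeta_v^2\ge\zeta_v^2/3$, which proves the claim. Since $\alpha_v\le1/4$, we conclude that
\[
d_v(\omega_v-\omega_v^2)\ge d_v\alpha_v(1-t_v)=\mu-(\hat d_v-d_v)\alpha_v-\frac{d_v}{\hat d_v}\alpha_vA_{vv}\ge N_{vv}-\bar\alpha\lambda .
\]
Adding the three contributions proves \eqref{eq:goal}.
\end{proof}

The stability lemma follows the log-determinant argument of~\cite{EKKL20}, in the R\'enyi divergence form used in~\cite{LM26}. We include a proof because our constraints differ from theirs.

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
Let $X,X'$ be the two optimizers, and let $\rho_i$ be the eigenvalues of $X^{-1/2}X'X^{-1/2}$. Put $\sigma_i=\rho_i^{1/2}-\rho_i^{-1/2}$. Since $X'-X$ has zero diagonal, \eqref{eq:kkt} gives
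\[
\mu\|\sigma\|_2^2=\mu\tr\bigl((X^{-1}-X'^{-1})(X'-X)\bigr)=\tr\bigl(L_{m-m'}(X'-X)\bigr).
\]
For $\chi=\one_u-\one_v$, let $y_i$ be the coordinates of $X^{1/2}\chi$ in an orthonormal eigenbasis of $X^{-1/2}X'X^{-1/2}$. By Cauchy--Schwarz and $r\le3$,
\[
|\chi^\top(X'-X)\chi|=\Bigl|\sum_i\sigma_i\rho_i^{1/2}y_i^2\Bigr|\le\|\sigma\|_2\sqrt{(\chi^\top X\chi)(\chi^\top X'\chi)}\le6\|\sigma\|_2 .
\]
Hence $\|\sigma\|_2\le6\|m-m'\|_1/\mu\le1/(4\nu)$. In particular, $\rho_i^{-1/2}\le2$. So $t_i=1-1/\rho_i$ satisfies $|t_i|\le2|\sigma_i|\le1/(2\nu)$.

After a linear change of coordinates, $P$ is a standard Gaussian and $Q$ has independent coordinates with variances $\rho_i$. A Gaussian integral, and the bound $-\log(1-t)\le t+t^2$ for $|t|\le1/2$, give
\[
\log\E_P\bigl[(P/Q)^\nu\bigr]=-\frac12\sum_i\bigl(\nu\log(1-t_i)+\log(1+\nu t_i)\bigr)\le\frac{\nu+\nu^2}2\sum_it_i^2\le4\nu^2\|\sigma\|_2^2 .
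\]
The bound on $\|\sigma\|_2$ finishes the proof.
\end{proof}

\section{Applications}\label{sec:applications}

The applications below use either the spectral guarantee or the dependence on $|S|$. We take $\beta=n^{-10}$, so that $\ell=O(\log(n/\delta))$.

\paragraph{Laplacian Release.}
Liu, Upadhyay and Zou~\cite{LUZ24} release the Laplacian with operator norm error $\tO(\Delta/\eps)$ when every vertex has at most $\Delta$ neighbors. They ask how to close the gap to the lower bound, which grows as the square root of the degree~\cite{EKKL20}. For unweighted graphs and constant $\eps$, Fan et al.~\cite{FLP26} obtain $\tO((n\Delta)^{1/4})$. We close the gap in terms of $\Delta$, up to logarithmic factors.

\begin{corollary}\label{cor:operator}
For every $\Delta\ge1$ there are polynomial time $(\eps,\delta)$-DP algorithms that output a non-negative weighted graph $H$ such that, with high probability:
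\begin{itemize}
\item[(a)] $\|L_G-L_H\|=O(\sqrt{\Delta\ell/\eps}+\ell/\eps)$, if all weighted degrees of $G$ are at most $\Delta$;
\item[(b)] $\|L_G-L_H\|=O(\sqrt\Delta\,\ell^{3/2}/\eps)$, if every vertex has at most $\Delta$ neighbors, whatever the weights.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), use $\|L_G\|\le2\Delta$ and Theorem~\ref{thm:main-sparse} with $\gamma=\min\{1,\sqrt{\ell/(\eps\Delta)}\}$.

For (b), let $t=3\ell/\eps$ and release the set $F=\{e:w_e+\Lap(3/\eps)>2t\}$. For $e\in F$, release $(w_e+\xi_e)_+$ with fresh noise $\xi_e\sim\Lap(3/\eps)$. Release the remaining graph by (a), with privacy $(\eps/3,\delta)$ and degree bound $3t\Delta$, and output the sum of the two graphs. This is $(\eps,\delta)$-DP by composition.

With high probability all of these Laplace variables have magnitude at most $t$. Then pairs in $F$ have weight above $t$, and the others have weight at most $3t$. The error outside $F$ is $O(t\sqrt\Delta)$ by (a), and the error on $F$ is $L_\xi$. Given $F$ and the magnitudes $|\xi_e|$, the matrix $L_\xi$ is a sum of fixed symmetric matrices $B_e$ with independent uniform signs, and $\|\sum_eB_e^2\|=2\|L_{\xi^2}\|\le4t^2\Delta$. Such a sum has norm at least $s$ with probability at most $2n\exp(-s^2/(2\|\sum_eB_e^2\|))$~\cite{Tro12}. So $\|L_\xi\|=O(t\sqrt{\Delta\ell})$ with high probability.
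\end{proof}

\paragraph{Sparsest Cut.}
The sparsity of a cut is $\phi_G(S)=w_G(S)/\min\{|S|,|V\setminus S|\}$, and $\phi(G)$ is its minimum over $\emptyset\subsetneq S\subsetneq V$. Polylogarithmic additive error was obtained in~\cite{EKK26} for cuts of constant balance. We need no balance condition.

\begin{corollary}
There is a polynomial time $(\eps,\delta)$-DP algorithm that, with high probability, outputs a cut $S$ with $\phi_G(S)\le O(\sqrt{\log n})\cdot(\phi(G)+\ell/\eps)$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main-sparse} with $\gamma=1/2$ gives $|\phi_G(S)-\phi_H(S)|\le\phi_G(S)/2+O(\ell/\eps)$ for every cut. Run the $O(\sqrt{\log n})$-approximation algorithm of~\cite{ARV09} on $H$.
\end{proof}

\paragraph{Expander Decomposition.}
The private expander decomposition of~\cite[Theorem 3.1]{ACD25} needs a sparsity parameter of at least $n^{0.5+o(1)}$. Using our synthetic graph inside their algorithm lowers this threshold to $n^{o(1)}$.

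\begin{corollary}
There is $\Psi=n^{o(1)}\log(1/\delta)/\eps$ such that, for every $\psi\ge\Psi$, a polynomial time $(\eps,\delta)$-DP algorithm outputs a partition of $V$ with the following properties, with high probability. Every part $U$ has $\phi(G[U])\ge\psi$, and the edges between parts have total weight at most $\psi\,n^{1+o(1)}$.
\end{corollary}
\begin{proof}
The algorithm of~\cite[Section 4]{ACD25} accesses the input only through their Theorem 4.2. That theorem is called on induced subgraphs $G'$, with a sparsity parameter $\psi'\ge\psi$, privacy parameters $(\eps/n^{o(1)},\delta/n^{o(1)})$ and failure probability $n^{-10}$. Its proof post-processes a private graph $\tG$. It uses the lower bound on $\psi'$ only to get the following two implications for all $S$, where $1\le d_{\exp}=\log^{O(1)}n$:
\[
w_{\tG}(S)\le0.9\psi'|S|\ \Rightarrow\ w_{G'}(S)\le\psi'|S|,\qquad
w_{G'}(S)\le\frac{\psi'|S|}{2d_{\exp}}\ \Rightarrow\ w_{\tG}(S)\le\frac{0.6\psi'|S|}{d_{\exp}} .
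\]
Compute $\tG$ by Theorem~\ref{thm:main-sparse} with $\gamma=1/20$. For a suitable $\Psi$ of the stated form,
\[
|w_{G'}(S)-w_{\tG}(S)|\le\frac{w_{G'}(S)}{20}+\frac{\psi'|S|}{20d_{\exp}},
\]
which gives both implications. The rest of their proof applies unchanged.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that private spectral sparsification is possible in polynomial time with additive error $O(\log(n/\delta)/(\eps\gamma))$ per vertex. The proof keeps a separate regret bound at each vertex and reads the dual solution of a semidefinite program as a matrix inequality.

Two questions remain. Our privacy analysis relies on Gaussian samples and needs $\delta>0$. Is a polylogarithmic error per vertex possible under pure DP? Our algorithm also solves polynomially many semidefinite programs. Can the same guarantee be obtained in time nearly linear in the size of the input?

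\appendix

\section{Proof of Lemma~\ref{lem:peeling}}\label{app:peeling}

\begin{proof}
Draw $\xi_v\sim\Lap(30/\eps)$ once for each vertex, and let $W=V$. For $j=0,\dots,J-1$, repeatedly scan $W$ in a fixed order. When $v$ is scanned, draw a fresh $\xi'\sim\Lap(30/\eps)$, and delete $v$ from $W$ at once if
\[
\sum_{u\in W\setminus\{v\}}b_{uv}+\xi'\le3k_j+\xi_v .
\]
When a whole scan deletes nothing, set $V_{j+1}=W$ and move to the next $j$. Order the vertices by time of deletion, with $V_J$ last in a fixed order.

There are at most $n+J$ scans, and so at most $3n^2$ Laplace variables. Except with probability $3n^2e^{-\ell}$, all have magnitude at most $30\ell/\eps\le k_0/2$. Then a vertex deleted at threshold $3k_j$ has weight at most $4k_j$ to later vertices. A vertex surviving the last scan at this threshold has weight at least $2k_j=k_{j+1}$ to $V_{j+1}$. Vertices of $V_J$ have degree at most $nk_0\le k_J$. This proves (i) and (ii).

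For privacy, fix the outcomes of all tests. They determine the set $W$ in each test, and their probability is a product of one factor per vertex. Each vertex survives a sequence of tests and is deleted at most once. For neighbors $b,b'$, every tested weight of $v$ changes by at most $\Delta_v=\deg_v(|b-b'|)$. Lower $\xi_v$ by $\Delta_v$, and lower the fresh noise in the deleting test, if there is one, by $2\Delta_v$. This maps noise values that give the fixed outcomes on $b$ to noise values that give them on $b'$. It changes the density by a factor of at most $e^{\eps\Delta_v/10}$. Since $\sum_v\Delta_v\le2$, the procedure is $(\eps/5)$-DP.
\end{proof}

\section{Implementation of Algorithm~\ref{alg:main}}\label{app:implementation}

The update in Line~\ref{ln:update} is explicit. It is the linear multiplicative update of~\cite{CMS07}, with a second-order correction in the style of~\cite{HK10}. Only the two convex programs need comment.

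\paragraph{The covariance matrices.}
In every round, $\|m\|_\infty\le3\lambda$ and $\mu\ge\lambda/4$. So \eqref{eq:row} gives $A_{vv}\le\mu+4n\lambda\le17n\mu$, and hence $X\succeq I/(17n^2)$. We may therefore add the constraint $X\succeq I/(34n^2)$ to \eqref{eq:sdp}. In the space of off-diagonal entries, the resulting convex set contains a ball of constant radius and has diameter $O(n)$. On this set, the objective divided by $\mu$ is $\poly(n)$-Lipschitz. It is also $1/(4n^2)$-strongly concave in the Frobenius norm, since $X\preceq2nI$.

The ellipsoid method thus finds a feasible $\tilde X$ with $\|\tilde X-X\|_F\le t$ in time $\poly(n,\log(1/t))$. By Pinsker's inequality, $N(0,\tilde X)$ and $N(0,X)$ are within total variation distance $\poly(n)\,t$. Choose $t$ so that these distances sum to at most $\delta\beta/10$ over all samples. The algorithm uses $X$ only through its sample. Hence, on every input, its output distribution changes by at most $\delta\beta/10$ in total variation. The implementation is therefore $(\eps,\delta)$-DP, because $\delta/2+(1+e^\eps)\delta\beta/10\le\delta$, and it fails with probability at most $\beta$.

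\paragraph{The final graph.}
Line~\ref{ln:fit} is a semidefinite feasibility problem in the non-negative weights of $\tG$. Every feasible point satisfies $\frac23L_{\tG}\preceq M+80\lambda I$, which bounds the feasible set. When \eqref{eq:M} holds, this set contains the cube $w+[0,\lambda/n]^{\binom V2}$. The ellipsoid method then finds a feasible point in time polynomial in $n$ and $\log(2+\|M\|/\lambda)$. If it finds none within this time, we return the empty graph. This step depends only on $M$, so it does not affect privacy.

\end{document}
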